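\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hypertexnames=false,colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\setlist[itemize]{itemsep=1pt, topsep=2pt}
\setlist[enumerate]{itemsep=1pt, topsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rev}[1]{#1^{\mathrm{R}}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Offer}{\textsc{Offer}}
\newcommand{\Report}{\textsc{Report}}
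\newcommand{\Det}{\mathcal{B}}

\title{Near-Optimal Deterministic Incremental Approximate\\ All-Pairs Shortest Paths in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic data structure that maintains $(1+\eps)$-approximate distances between all pairs of vertices of a directed graph under edge insertions and weight decreases. For edge weights in $\{0\}\cup[1,W]$, its total update time is $O((mn+n^2\log n)\log^2(n)\log(nW)/\eps)$, plus constant time per update. This is $\Ot(mn/\eps)$\footnote{The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$.} for polynomially bounded weights, at every density.

Against an adaptive adversary, G\'orkiewicz and Karczmarz obtained $\Ot(m^{3/2}n^{3/4})$ total time deterministically and $\Ot(m^{4/3}n^{5/6})$ with randomization. Interior point methods have since lowered this to $m^{1+o(1)}n$. A bound of $\Ot(mn)$ for all densities was known only for Bernstein's randomized data structure, which needs an oblivious adversary.

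Our data structure consists of pruned runs of Dijkstra's algorithm scheduled by a binary counter. Its joint dependence on $m$, $n$ and $\eps$ cannot be improved polynomially unless the online matrix-vector multiplication conjecture fails.
\end{abstract}

\section{Introduction}
A \emph{dynamic shortest paths} data structure keeps track of the distances in a graph $G=(V,E)$ whose edges change over time. In the \emph{incremental} setting edges are only inserted or made lighter, and in the \emph{decremental} setting they are only deleted or made heavier. In both settings the usual measure of efficiency is the \emph{total update time}, summed over the whole sequence of updates. We write $n$ for the number of vertices and $m$ for the largest number of edges that the graph ever has.

Many fast dynamic algorithms are randomized and are analyzed against an \emph{oblivious} adversary, whose updates may not depend on the answers it has seen. This assumption typically fails when the data structure is a subroutine of another algorithm that acts on those answers. Such applications need correctness against an \emph{adaptive} adversary, which every deterministic data structure provides.

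\subsection{Incremental shortest paths}
We study the incremental problem in weighted \emph{directed} graphs. In the following summary we assume that $m\geq n$, that the weights are polynomially bounded and, where $\eps$ is not displayed, that $\eps$ is constant.

\paragraph{Exact data structures.}
All-pairs reachability can be maintained in $O(mn)$ total time~\cite{Ita86}, and all-pairs shortest paths (APSP) of an unweighted digraph in $\Ot(n^3)$ total time~\cite{AIMN91}. With weights, exact answers are expensive. Under the Min-Weight 4-Clique Hypothesis, even a single distance requires $m^{2-o(1)}$ total time~\cite{SVXY25}. Work on weighted digraphs therefore concentrates on $(1+\eps)$-approximation.

\paragraph{Approximate SSSP.}
For single-source shortest paths (SSSP), a weighted variant of the Even--Shiloach tree~\cite{ES81,Ber16} takes $\Ot(mn)$ total time. Probst Gutenberg, Vassilevska Williams and Wein~\cite{PVW20} achieved $\Ot(n^2)$. For sparse graphs, Kyng, Meierhans and Probst Gutenberg~\cite{KMP22}, improving on Chechik and Zhang~\cite{CZ21}, achieved $\Ot(m^{3/2})$ deterministically and $\Ot(m^{4/3})$ with randomization.

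Liu~\cite{Liu25} then gave a deterministic data structure with $m^{1+o(1)}$ total update time. Cui, Li, Miao and Wang~\cite{CLMW26} improved its dependence on the accuracy, obtaining $m^{1+o(1)}/\eps$. Both results use interior point methods together with the dynamic min-ratio cycle data structure of~\cite{CKLMP24}. The $m^{o(1)}$ overhead of that data structure is larger than any power of $\log m$.

\paragraph{Approximate APSP.}
Bernstein~\cite{Ber16} gave a randomized data structure with $O(mn\log^4(n)\log(nW)/\eps)$ total update time, where $W$ bounds the weights. It relies on randomly sampled hub vertices and assumes an oblivious adversary. Karczmarz and \L\k{a}cki gave deterministic data structures with total update times $\Ot(mn^{4/3})$~\cite{KL19} and $O(n^3\log(n)\log(nW)/\eps)$~\cite{KL20}. For sparse graphs, G\'orkiewicz and Karczmarz~\cite{GK25} obtained $\Ot(m^{3/2}n^{3/4})$ deterministically, and $\Ot(m^{4/3}n^{5/6})$ with randomization against an adaptive adversary.

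Outside of very dense graphs, the best bound known against an adaptive adversary is now $m^{1+o(1)}n/\eps$. It is obtained by running the SSSP data structure of~\cite{CLMW26} from each vertex. To our knowledge, it has remained open whether Bernstein's $\Ot(mn)$ bound can be attained against an adaptive adversary, even with randomization and even for $m=O(n)$.

\subsection{Our contribution}
We attain this bound deterministically.

\begin{theorem}\label{t:main}
Let $\eps\in(0,1)$ and let $G=(V,E)$ be a digraph with edge weights in $\{0\}\cup[1,W]$ that undergoes edge insertions and weight decreases. There is a deterministic data structure that explicitly maintains estimates $d:V\times V\to[0,\infty]$ with
\[ \dist_G(u,v)\leq d(u,v)\leq(1+\eps)\cdot\dist_G(u,v)\qquad\text{for all }u,v\in V. \]
It uses $O(n^2\log n)$ space, and its total update time is
\[ O\bigl((mn+n^2\log n)\log^2(n)\log(nW)/\eps+\Delta\bigr), \]
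where $m$ is the final number of edges and $\Delta$ is the number of updates.
\end{theorem}

Theorem~\ref{t:main} improves both all-pairs bounds of~\cite{GK25} by polynomial factors. It replaces the $m^{o(1)}$ overhead of~\cite{Liu25,CLMW26} by a polylogarithmic one. It is also faster than the oblivious data structure of~\cite{Ber16}, by a factor between $\log n$ and $\log^2 n$. For $m=\omega(n^2/\log n)$ the bound of~\cite{KL20} remains smaller, by at most a factor $O(\log n)$.

We prove a somewhat more general statement, Theorem~\ref{t:general}. If the updated edges have only $k$ distinct heads, then the distances from a set $S$ of sources can be maintained in $\Ot((|S|+k)m/\eps+\Delta)$ total time. The data structure can also report paths and answer queries about past versions of the graph (Section~\ref{sec:extensions}).

\paragraph{Optimality.}
For constant $\eps$, a total time of about $mn$ is necessary under the online matrix-vector multiplication (OMv) conjecture~\cite{HKNS15}. Section~\ref{sec:lower} adapts the standard reduction to show that, when weight decreases are allowed, the whole product $mn/\eps$ is necessary up to subpolynomial factors. For $m=O(n)$ it gives an unconditional $\Omega(n^2/\eps)$ bound, which Theorem~\ref{t:main} matches up to logarithmic factors.

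\paragraph{Main idea.}
The natural way to save work is to stop a search at any vertex whose recorded distance would not improve by a factor $1+\xi$, for a small $\xi$. Every vertex that is explored then pays for itself with a drop of its record. The difficulty is that a shortest path may contain many new edges, each contributing a gain too small to be propagated, and these lost gains add up.

Let $H$ be an earlier version of $G$. Call a path in $G$ \emph{replaceable} if $H$ has a path with the same endpoints that is at most $1+\xi$ times heavier. A concatenation of replaceable paths is replaceable \emph{with the same factor}, however many pieces it has. Now take a shortest $s\to y$ path in $G$ and remove its longest replaceable suffix. If anything remains, it is an $s\to z$ path that ends with an updated edge and has no nonempty replaceable suffix.

Consider a backward search from $z$ that stops only where it has a record of an almost equally good path to $z$ in $H$. This search never stops on the remaining path. It therefore reaches $s$ with \emph{no error at all}, regardless of the number of updated edges on the way. One forward search from $s$ then handles the removed suffix. Together the two searches either find an accurate $s\to y$ path or show that $\dist_H(s,y)\leq(1+\xi)^2\dist_G(s,y)$. A binary counter chooses the versions $H$ so that each estimate suffers this loss only $O(\log n)$ times.

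\paragraph{Relation to earlier techniques.}
The closest work is~\cite{GK25}. Our pruned search is a variant of the propagation procedure of~\cite{CZ21,KMP22,GK25}, and we charge its cost to drops of the stored values as they do. Hierarchies of logarithmic depth that lose a factor $1+\xi$ per level appear in~\cite{KMP22,GK25,MMNNS25,CLMW26}, and the binary counter schedule is that of Bentley and Saxe~\cite{BS80}. Liu~\cite{Liu25} also reduces his problem to detecting distance drops, with a very different detector. Finding the affected sources by a backward search and then the affected targets by forward searches is a standard way to process \emph{one} insertion \emph{exactly}; see, e.g.,~\cite{AIMN91,BMOS17}.

The new ingredient is the decomposition described above. It shows that two rounds of pruned searches handle an \emph{arbitrarily large batch} of updates at a loss of only $(1+\xi)^2$. In~\cite{GK25}, estimates are fed into other components as shortcut weights, so the error grows with each phase and has to be reset periodically. Our searches never read the maintained estimates.

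\paragraph{What remains open.}
Our approach needs a backward search from the head of every updated edge. It therefore does not give $\Ot(m)$ total time for incremental SSSP under arbitrary insertions. Nor does it give a deterministic $\Ot(mn)$ bound for decremental APSP. We leave both questions open.

\subsection{Further related work}
In the \emph{offline} setting, where all updates are known in advance, approximate incremental SSSP can be solved in $\Ot(m/\eps)$ time~\cite{GK25,MMNNS25}. Cui et al.~\cite{CLMW26} also maintain decremental single-source distances deterministically in $m^{1+o(1)}/\eps$ time. For decremental APSP in \emph{undirected unweighted} graphs, a deterministic $\Ot(mn/\eps)$ bound is known~\cite{HKN16}. For the fully dynamic problem see, e.g.,~\cite{DI04}.

\subsection{Organization}
Section~\ref{sec:prelims} fixes notation and Section~\ref{sec:search} analyzes the pruned search. Section~\ref{sec:detector} uses it to process a batch of updates. Section~\ref{sec:apsp} proves Theorem~\ref{t:main} and its extensions, and Section~\ref{sec:lower} contains the lower bounds.

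\section{Preliminaries}\label{sec:prelims}
All graphs are directed, have the same vertex set $V$ of size $n\geq 2$, and have no loops or parallel edges. The edge $uv$ has tail $u$, head $v$ and weight $w_G(uv)\in\{0\}\cup[1,W]$. We put $w_G(uv)=\infty$ if $G$ has no such edge. An \emph{update} lowers one value $w_G(uv)$, so it is either an insertion or a weight decrease. The initial graph is arbitrary. Arithmetic operations and comparisons on weights take constant time.

A path may be empty and may repeat vertices. Its weight $w_G(P)$ is the sum of the weights of its edges. The least weight of a $u\to v$ path is $\dist_G(u,v)$, which is $\infty$ if there is no such path. If $H$ is an earlier version of $G$, then every path $P$ in $H$ is also a path in $G$, with $w_G(P)\leq w_H(P)$. In particular, $\dist_G\leq\dist_H$.

We denote by $\rev{G}$ the graph $G$ with all edges reversed, and we keep adjacency lists for both $G$ and $\rev{G}$.

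\section{Dijkstra-like search with records}\label{sec:search}
Let $\xi\in(0,1)$ be an accuracy parameter, and put
\[ \ell:=2+\lceil\log_{1+\xi}(2nW)\rceil=O(\log(nW)/\xi). \]

The procedure $\Search$ (Algorithm~\ref{alg:search}) takes a digraph $\Gamma$, which will be $G$ or $\rev{G}$, a \emph{record vector} $M:V\to[0,\infty]$, and a list $A$ of \emph{seeds}. A seed is a pair $(a,\lambda)$ with $a\in V$ and $\lambda\in\{0\}\cup[1,nW]$. The procedure runs Dijkstra's algorithm from the seeds, but it accepts a label for a vertex $x$ only if that label beats the record $M(x)$ by a factor of more than $1+\xi$. The records are overwritten only at the end. The procedure returns the set $X$ of explored vertices and their labels $f$, where $f(x)=\infty$ for $x\notin X$.

\begin{algorithm}[t]
\caption{$\Search(\Gamma,M,A)$}\label{alg:search}
\begin{algorithmic}[1]
  \State Let $X:=\emptyset$, let $f\equiv\infty$, and let $Q$ be an empty priority queue keyed with $f(\cdot)$
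  \For{$(a,\lambda)\in A$}
    \State $\Offer(a,\lambda)$
  \EndFor
  \While{$Q\neq\emptyset$}
    \State Extract from $Q$ a vertex $x$ with minimum key
    \For{each edge $xy$ of $\Gamma$}
      \State $\Offer(y,\,f(x)+w_\Gamma(xy))$
    \EndFor
  \EndWhile
  \State Set $M(x):=f(x)$ for all $x\in X$
  \State \Return $(X,f)$
  \Statex
  \Procedure{Offer}{$x,\lambda$}
    \If{$\lambda<f(x)$ \textbf{and} $(1+\xi)\lambda<M(x)$}
      \State Set $f(x):=\lambda$ and add $x$ to $X$
      \State Insert $x$ into $Q$, or decrease its key if it is already there
    \EndIf
  \EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{observation}\label{o:labels}
Every $x\in X$ is extracted from $Q$ exactly once, and $f(x)$ does not change afterwards. Moreover, $f(x)=\lambda+w_\Gamma(P)$ for some seed $(a,\lambda)$ and some simple $a\to x$ path $P$ in $\Gamma$.
\end{observation}
\begin{proof}
The weights are non-negative, so after $x$ is extracted, all keys in $Q$ and all later offers are at least $f(x)$. Hence $x$ accepts no further offer. The last offer that $x$ accepted came either from a seed or from a vertex extracted before $x$. Tracing these offers back to a seed gives $P$.
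\end{proof}

The next lemma says that the search follows any given path without error, unless some vertex on that path already holds an almost equally good record.

\begin{lemma}\label{l:follow}
Consider a call $\Search(\Gamma,M,A)$, with $M$ denoting the records before the call. Let $(a,\lambda)\in A$ and let $P$ be an $a\to y$ path in $\Gamma$. Then at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
  \item $y\in X$ and $f(y)\leq\lambda+w_\Gamma(P)$;
  \item some prefix $P'=a\to x$ of $P$, possibly empty or equal to $P$, satisfies $M(x)\leq(1+\xi)(\lambda+w_\Gamma(P'))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a=x_0,\ldots,x_p=y$ be the vertices of $P$, and let $\lambda_i$ be $\lambda$ plus the weight of the first $i$ edges of $P$. Suppose that (ii) fails, so that $(1+\xi)\lambda_i<M(x_i)$ for all $i$. Then any offer of value at most $\lambda_i$ made to $x_i$ passes the test against $M(x_i)$. After such an offer we have $x_i\in X$ and $f(x_i)\leq\lambda_i$.

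We show by induction on $i$ that $x_i$ receives such an offer. For $i=0$ it comes from the seed. If $x_i$ receives one and $i<p$, then $x_i$ is extracted with $f(x_i)\leq\lambda_i$. It then offers $x_{i+1}$ the value $f(x_i)+w_\Gamma(x_ix_{i+1})\leq\lambda_{i+1}$. The case $i=p$ gives (i).
\end{proof}

We now bound the cost of all the searches that share one record vector.

\begin{lemma}\label{l:charge}
Suppose that $M\equiv\infty$ initially, and that $M$ is modified only by a sequence of calls $\Search(\Gamma_i,M,A_i)$, where the $\Gamma_i$ are versions of an incremental graph with at most $m$ edges. Then each vertex is explored in at most $\ell$ of the calls. The calls take $O\bigl((m+n\log n)\ell+\sum_i(|A_i|+1)\bigr)$ time in total.
\end{lemma}
\begin{proof}
By Observation~\ref{o:labels}, all finite labels lie in $\{0\}\cup[1,2nW]$. Whenever $x$ is explored, its record is replaced by a label $f(x)$ with $(1+\xi)f(x)<M(x)$. So at most $1+\log_{1+\xi}(2nW)$ positive values are ever written to $M(x)$. Once $M(x)=0$, the vertex $x$ is never explored again. This proves the first claim.

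Implement $Q$ as a Fibonacci heap~\cite{FT87}, so that an offer takes $O(1)$ and an extraction takes $O(\log n)$ amortized time. Keep $f$ in an array that is allocated once. At the end of a call, copy its entries on $X$ to the output and reset them to $\infty$. A call then costs $O(|A_i|+1)$, plus $O(\mathrm{outdeg}_{\Gamma_i}(x)+\log n)$ for each explored vertex $x$. Summing over the at most $\ell$ explorations of each vertex gives the bound.
\end{proof}

\section{A data structure for detecting distance drops}\label{sec:detector}
In this section we build a \emph{detector}. It is invoked from time to time with a batch of recent updates. It reports an accurate distance for every pair whose distance has dropped noticeably because of that batch.

\begin{theorem}\label{t:detector}
Let $\xi\in(0,1)$, let $G$ be an incremental digraph whose adjacency lists are maintained externally, and let $\emptyset\neq S\subseteq V$. There is a deterministic data structure supporting the following operation $\Report(F)$.

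The argument $F$ is a list of edges of $G$. The caller guarantees that there is a version $H$ of $G$ such that
\begin{itemize}
  \item $F$ contains every edge $e$ with $w_G(e)<w_H(e)$, and
  \item $H$ is not older than the version of $G$ at the previous call of $\Report$, if there was one.
\end{itemize}
The operation returns a list of triples $(s,y,\lambda)$, where $s\in S$, $y\in V$, and $\lambda$ is the weight of an $s\to y$ path in the current graph $G$. For every $(s,y)\in S\times V$, at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
  \item the list contains a triple $(s,y,\lambda)$ with $\lambda\leq(1+\xi)\cdot\dist_G(s,y)$;
  \item $\dist_H(s,y)\leq(1+\xi)^2\cdot\dist_G(s,y)$.
\end{enumerate}
The total time is $O\bigl((|S|+k)(m+n\log n)\ell+\sum(|F|+1)\bigr)$. Here the sum ranges over all calls, and $k$ is the number of distinct heads among the edges of all the lists $F$.
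\end{theorem}

The graph $H$ is used only in the analysis. The detector does not need access to it.

\subsection{Basic setup}
The detector stores a \emph{forward} record vector $M_s$ for each $s\in S$. It also stores a \emph{backward} record vector $\rev{M}_z$ for each vertex $z$ that has appeared as the head of an edge in some $F$; this vector is created when $z$ first appears. All record vectors start as $\infty$. The entry $M_s(y)$ describes paths from $s$ to $y$, and $\rev{M}_z(x)$ describes paths from $x$ to $z$.

The operation $\Report(F)$ is shown in Algorithm~\ref{alg:report}. It first searches backward from each head $z$, starting along the edges of $F$ that enter $z$. Each source $s$ reached by this search receives a seed at $z$. It then runs one forward search for each source that received a seed. All the searches use the whole current graph.

\begin{algorithm}[t]
\caption{$\Report(F)$}\label{alg:report}
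\begin{algorithmic}[1]
  \State Let $A_s$ be an empty list for every $s\in S$
  \For{each vertex $z$ that is the head of an edge in $F$}
    \State $(X,r_z):=\Search\bigl(\rev{G},\,\rev{M}_z,\,\{(u,w_G(uz)):uz\in F\}\bigr)$
    \For{$s\in X\cap S$}
      \State Append the seed $(z,r_z(s))$ to $A_s$
    \EndFor
  \EndFor
  \For{each $s\in S$ with $A_s\neq\emptyset$}
    \State $(X,f_s):=\Search(G,M_s,A_s)$
    \State Output $(s,y,f_s(y))$ for every $y\in X$
  \EndFor
\end{algorithmic}
\end{algorithm}

By Observation~\ref{o:labels}, a finite label $r_z(x)$ is the weight of an $x\to z$ path in $G$ with at most $n$ edges. In particular, $r_z(s)\in\{0\}\cup[1,nW]$, so the forward seeds are valid. By the same observation, a finite label $f_s(y)$ is the weight of an $s\to y$ path in $G$, as Theorem~\ref{t:detector} requires.

\subsection{Correctness analysis}
Fix a call $\Report(F)$ and the corresponding version $H$. In this subsection, $M_s$ and $\rev{M}_z$ denote the records at the start of the call. Each record vector is used by at most one search of the call, so these are the values that the searches test against.

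\begin{observation}\label{o:records}
For all records, $M_s(y)\geq\dist_H(s,y)$ and $\rev{M}_z(x)\geq\dist_H(x,z)$.
\end{observation}
\begin{proof}
A finite record was written during an earlier call. It is the weight of a path with the indicated endpoints in the version of $G$ at that call. That version is not newer than $H$, so its distances are at least those of $H$.
\end{proof}

\begin{definition}[replaceable paths]
A path $P=x\to y$ in $G$ is \emph{replaceable} if
\[ \dist_H(x,y)\leq(1+\xi)\cdot w_G(P). \]
\end{definition}

\begin{lemma}\label{l:split}
Every path $P$ in $G$ can be written as $P=P_1P_2$, where $P_2$ is replaceable and no nonempty suffix of $P_1$ is replaceable. If $P_1$ is nonempty, then its last edge belongs to $F$.
\end{lemma}
\begin{proof}
The empty suffix of $P$ is replaceable. Let $P_2=z\to y$ be the replaceable suffix with the most edges, and let $P_1$ be the rest of $P$. Suppose that a nonempty suffix $P'=x\to z$ of $P_1$ is replaceable. Then
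\[ \dist_H(x,y)\leq\dist_H(x,z)+\dist_H(z,y)\leq(1+\xi)\bigl(w_G(P')+w_G(P_2)\bigr). \]
So $P'P_2$ is replaceable, contrary to the choice of $P_2$.

An edge $e$ of $G$ outside $F$ has $w_H(e)=w_G(e)$, and hence forms a replaceable path. It therefore cannot be the last edge of $P_1$.
\end{proof}

The backward searches traverse the first part of this decomposition without any loss.

\begin{lemma}\label{l:backward}
Let $s\in S$, and let $P_1=s\to z$ be a path in $G$ that ends with an edge of $F$ and has no nonempty replaceable suffix. Then $A_s$ receives a seed $(z,\lambda)$ with $\lambda\leq w_G(P_1)$.
\end{lemma}
\begin{proof}
Let $uz\in F$ be the last edge of $P_1$. The backward search from $z$ is run, and $(u,w_G(uz))$ is one of its seeds. Apply Lemma~\ref{l:follow} to this seed and to the $u\to s$ path in $\rev{G}$ obtained by removing the last edge of $P_1$ and reversing the rest.

If alternative (ii) holds, then some nonempty suffix $P'=x\to z$ of $P_1$ satisfies
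\[ \rev{M}_z(x)\leq(1+\xi)\cdot w_G(P'). \]
By Observation~\ref{o:records}, $P'$ is then replaceable, a contradiction. So alternative (i) holds: $s$ is explored and $r_z(s)\leq w_G(P_1)$.
\end{proof}

\begin{lemma}\label{l:dichotomy}
Every pair $(s,y)\in S\times V$ satisfies (a) or (b) of Theorem~\ref{t:detector}.
\end{lemma}
\begin{proof}
If $\dist_G(s,y)=\infty$, then (b) holds. Otherwise, let $P$ be a shortest $s\to y$ path in $G$. Write $P=P_1P_2$ as in Lemma~\ref{l:split}, with $P_1=s\to z$ and $P_2=z\to y$. If $P_1$ is empty, then $P$ is replaceable and (b) holds.

Suppose that $P_1$ is nonempty. By Lemma~\ref{l:backward}, the forward search for $s$ is run, and it has a seed $(z,\lambda)$ with $\lambda\leq w_G(P_1)$. Since $P_2$ is replaceable, $H$ contains a $z\to y$ path $R$ with $w_H(R)\leq(1+\xi)w_G(P_2)$. Thus
\begin{equation}\label{eq:detour}
  \lambda+w_H(R)\leq(1+\xi)\cdot\dist_G(s,y).
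\end{equation}
The path $R$ also exists in $G$. Apply Lemma~\ref{l:follow} to the seed $(z,\lambda)$ and the path $R$.

In case (i), $y$ is explored and $f_s(y)\leq\lambda+w_G(R)\leq\lambda+w_H(R)$. By~\eqref{eq:detour}, (a) holds.

In case (ii), we can write $R=R_1R_2$ with $R_1=z\to x$ and $M_s(x)\leq(1+\xi)(\lambda+w_G(R_1))$. Using Observation~\ref{o:records}, the fact that $R_2$ lies in $H$, and~\eqref{eq:detour}, we obtain
\begin{align*}
  \dist_H(s,y)&\leq M_s(x)+w_H(R_2)\\
  &\leq(1+\xi)\bigl(\lambda+w_H(R_1)\bigr)+w_H(R_2)\\
  &\leq(1+\xi)\bigl(\lambda+w_H(R)\bigr)\\
  &\leq(1+\xi)^2\cdot\dist_G(s,y).
\end{align*}
Hence (b) holds.
\end{proof}

\subsection{Running time analysis}
There are $|S|+k$ record vectors, and each is created in $O(n)$ time. By Lemma~\ref{l:charge}, the searches that use any one of them take $O((m+n\log n)\ell)$ time over all calls, plus time linear in the number of their seeds. (A search is run only if it has at least one seed.)

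The backward searches have at most $\sum|F|$ seeds in total. Each forward seed comes from one exploration of a vertex by a backward search. By Lemma~\ref{l:charge}, there are thus at most $kn\ell$ forward seeds in total. Likewise, at most $|S|n\ell$ triples are output.

To group the edges of $F$ by head and the forward seeds by source, we use arrays of buckets that are allocated once, together with a list of the nonempty buckets. We empty these buckets at the end of the call. The grouping then takes time linear in the number of items, and no call needs to iterate over all of $S$ or $V$. Together with Lemma~\ref{l:dichotomy}, this proves Theorem~\ref{t:detector}.

\section{Incremental all-pairs shortest paths}\label{sec:apsp}
We now combine logarithmically many detectors. The time bound of Theorem~\ref{t:main} is the case $S=V$ of the following result, since $k\leq n$.

\begin{theorem}\label{t:general}
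Let $\eps\in(0,1)$, let $G$ be a digraph with edge weights in $\{0\}\cup[1,W]$ that undergoes $\Delta$ insertions and weight decreases, and let $\emptyset\neq S\subseteq V$. There is a deterministic data structure that explicitly maintains estimates $d:S\times V\to[0,\infty]$ with
\[ \dist_G(s,y)\leq d(s,y)\leq(1+\eps)\cdot\dist_G(s,y)\qquad\text{for all }s\in S,\ y\in V. \]
Its total update time is $O\bigl((|S|+k)(m+n\log n)\log^2(n)\log(nW)/\eps+\Delta\bigr)$, where $m$ is the final number of edges and $k$ is the number of distinct heads of updated edges.
\end{theorem}

Put $L:=\lceil 2\log_2 n\rceil$ and $\xi:=\eps/(4L+2)$. The data structure does not need to know $m$, $k$, $W$ or $\Delta$ in advance.

\paragraph{Filtering the updates.}
We first discard insignificant weight decreases in the standard way (see, e.g.,~\cite{Ber16,GK25}). We keep a \emph{working graph} $G'$, initially equal to $G$. An update that lowers the weight of $e$ to $\lambda$ is \emph{accepted}, and applied to $G'$, if and only if $(1+\xi)\lambda<w_{G'}(e)$. In particular, every insertion is accepted. At all times $w_G(e)\leq w_{G'}(e)\leq(1+\xi)w_G(e)$ for every $e$, so
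\begin{equation}\label{eq:filter}
  \dist_G\leq\dist_{G'}\leq(1+\xi)\cdot\dist_G.
\end{equation}
By the same count as in Lemma~\ref{l:charge}, each edge has at most $\ell$ accepted updates. The number $U$ of accepted updates thus satisfies $U\leq m\ell$. Let $G^t$ be the working graph after $t$ accepted updates.

\paragraph{The levels.}
We run $L$ independent detectors $\Det_0,\ldots,\Det_{L-1}$ of Theorem~\ref{t:detector} on the working graph, each with source set $S$ and parameter $\xi$. We initialize $d(s,\cdot):=\dist_{G^0}(s,\cdot)$ for all $s\in S$ using Dijkstra's algorithm. After the $t$-th accepted update has been applied to the working graph, we run Algorithm~\ref{alg:update}.

\begin{algorithm}[h]
\caption{\textsc{Process}$(t)$}\label{alg:update}
\begin{algorithmic}[1]
  \If{$2^L$ divides $t$}
    \State Set $d(s,\cdot):=\dist_{G^t}(s,\cdot)$ for all $s\in S$, using Dijkstra's algorithm
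  \Else
    \State Let $j<L$ be the largest integer such that $2^j$ divides $t$
    \State Let $F$ list the edges of the accepted updates numbered $t-2^j+1,\ldots,t$
    \For{each triple $(s,y,\lambda)$ returned by $\Det_j.\Report(F)$}
      \State $d(s,y):=\min(d(s,y),\lambda)$
    \EndFor
  \EndIf
\end{algorithmic}
\end{algorithm}

\begin{observation}\label{o:legal}
The call of $\Det_j$ at time $t$ meets the requirements of Theorem~\ref{t:detector} with $H=G^{t-2^j}$. Each accepted update contributes to at most one list passed to $\Det_j$.
\end{observation}
\begin{proof}
The list $F$ contains all edges whose weights differ in $G^{t-2^j}$ and $G^t$. The detector $\Det_j$ is called exactly at the times $t\equiv 2^j\pmod{2^{j+1}}$. So its previous call, if any, took place at time $t-2^{j+1}<t-2^j$. Both claims follow.
\end{proof}

\subsection{Estimate error analysis}
Let $d^t$ denote the estimates after the $t$-th accepted update has been processed, with $d^0$ the initial estimates. Every finite estimate is the weight of a path in some version of the working graph, so $d^t\geq\dist_{G^t}$. It follows that the estimates never increase, not even when they are recomputed exactly.

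\begin{lemma}\label{l:error}
Let $h(t)$ be the number of ones in the binary representation of $t\bmod 2^L$. Then for all $t$, all $s\in S$ and all $y\in V$,
\[ d^t(s,y)\leq(1+\xi)^{2h(t)}\cdot\dist_{G^t}(s,y). \]
\end{lemma}
\begin{proof}
We use induction on $t$. If $2^L$ divides $t$, which includes $t=0$, then the estimates are exact. Otherwise, let $j$ be as in Algorithm~\ref{alg:update} and put $\tau:=t-2^j$. Then $h(\tau)=h(t)-1$. By Observation~\ref{o:legal}, the pair $(s,y)$ satisfies (a) or (b) of Theorem~\ref{t:detector} for the graphs $G^t$ and $H=G^\tau$.

If (a) holds, then $d^t(s,y)\leq(1+\xi)\dist_{G^t}(s,y)$, which suffices because $h(t)\geq 1$. If (b) holds, then the monotonicity of the estimates and the induction hypothesis give
\[
  d^t(s,y)\leq d^\tau(s,y)\leq(1+\xi)^{2h(\tau)}\dist_{G^\tau}(s,y)\leq(1+\xi)^{2h(\tau)+2}\dist_{G^t}(s,y).
\]
Since $2h(\tau)+2=2h(t)$, the lemma follows.
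\end{proof}

We have $h(t)\leq L$ and $(1+\xi)^{2L+1}\leq e^{\eps/2}\leq 1+\eps$. So Lemma~\ref{l:error} and~\eqref{eq:filter} show that after every update, accepted or not,
\[ \dist_G(s,y)\leq d(s,y)\leq(1+\xi)^{2L+1}\dist_G(s,y)\leq(1+\eps)\cdot\dist_G(s,y). \]

\subsection{Running time analysis}
To filter an update we must locate its edge in $G'$. When a vertex first occurs as the head of an update, we build in $O(n)$ time an array of its incoming edges, indexed by their tails. Filtering and maintaining the adjacency lists then take $O(kn+\Delta)$ time in total.

The estimates are computed exactly at most $1+U/2^L\leq 1+m\ell/n^2\leq 1+\ell$ times. Each such computation takes $O(|S|(m+n\log n))$ time.

By Observation~\ref{o:legal}, the lists passed to a single detector have total length at most $U\leq m\ell$, and none of them is empty. By Theorem~\ref{t:detector}, each detector therefore takes $O((|S|+k)(m+n\log n)\ell)$ time. This also covers forming its lists and processing its output.

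Summing over the $L$ detectors, the total update time is
\[ O\bigl((|S|+k)(m+n\log n)\cdot L\ell+\Delta\bigr),\qquad\text{where } L\ell=O(\log^2(n)\log(nW)/\eps). \]
This proves Theorem~\ref{t:general}.

For the space bound, note that each detector stores at most $2n$ record vectors and uses $O(n^2)$ temporary space. Only the last $2^L=O(n^2)$ accepted updates need to be kept. The total space is thus $O(n^2\log n)$, which completes the proof of Theorem~\ref{t:main}.

\subsection{Extensions}\label{sec:extensions}
The two extensions below keep the total update time. Each increases the space to $O(|S|nL\ell+knL\ell+n^2)$.

\paragraph{Reporting paths.}
Whenever a search extracts a vertex, we create a node that is never modified afterwards. The node stores the edge along which the final label was offered, and a pointer to the node of the vertex that made the offer. If the label came from a backward seed, the node stores just the edge $uz$ of that seed. If it came from a forward seed $(z,r_z(s))$, the node instead points to the node of $s$ in the backward search from $z$. We treat the exact runs of Dijkstra's algorithm in the same way, and we store with each finite estimate $d(s,y)$ a pointer to the node that produced it.

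Following the pointers recovers an $s\to y$ path $P$, not necessarily simple, in $O(|P|+1)$ time. Its weight in the working graph was $d(s,y)$ when it was found. Since weights only decrease, $P$ is a path in the current graph $G$ with $w_G(P)\leq d(s,y)$.

\paragraph{Queries about past versions.}
By Lemma~\ref{l:charge}, each detector reports a given pair at most $\ell$ times, and there are at most $\ell+1$ exact computations. So each estimate changes $O(L\ell)$ times. We store these changes in an array, together with the numbers of the updates that caused them. A binary search then returns a $(1+\eps)$-approximate distance in any past version of $G$ in $O(\log(L\ell))$ time. This is $O(\log\log n)$ for polynomial weights and constant $\eps$. The corresponding all-pairs data structure of~\cite{GK25} needs the whole update sequence in advance, whereas ours is built online.

\section{Lower bounds}\label{sec:lower}
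This section shows that the product $mn/\eps$ in Theorem~\ref{t:main} is necessary. The reduction is the usual one from~\cite{HKNS15}, repeated for $\Theta(1/\eps)$ rounds with decreasing weights. We use the following conjecture from that paper.

\begin{conjecture}[OMv~\cite{HKNS15}]
Suppose an algorithm is given an $N\times N$ Boolean matrix $B$ and then $N$ Boolean vectors, one at a time. It must output each Boolean product $Bv$ before it sees the next vector. For no constant $\delta>0$ can this be done in $O(N^{3-\delta})$ time with error probability at most $1/3$.
\end{conjecture}

\begin{theorem}\label{t:lower}
Fix constants $\beta\in[0,1]$ and $\gamma\geq 0$, and put $K:=\lceil n^\gamma\rceil$ and $\eps:=1/(4K)$. Consider data structures that explicitly maintain $(1+\eps)$-approximate all-pairs distances under insertions and weight decreases, in $n$-vertex digraphs with $O(n^{1+\beta})$ edges and integer weights in $[0,2K]$.
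\begin{enumerate}[label=(\roman*)]
  \item If $\beta=0$, then some sequence of $O(n/\eps)$ updates forces $\Omega(n^2/\eps)$ changes of the estimates.
  \item If $\beta>0$ and the OMv conjecture holds, then for no constant $\delta\in(0,1)$ is there such a data structure with total update time $O((n^{2+\beta}/\eps)^{1-\delta}+\Delta)$. This holds even if it need only be correct with high probability against an oblivious adversary.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $p:=\lfloor n/3\rfloor$, $q:=\lceil p^\beta\rceil\leq p$ and $N:=pK$. We first show how one instance of the data structure multiplies a $p\times q$ Boolean matrix $C$ by $N$ vectors that arrive online.

Take vertices $a_1,\ldots,a_p$, $b_1,\ldots,b_q$ and $c_1,\ldots,c_p$, and add isolated vertices to reach $n$. Insert an edge $b_jc_i$ of weight $0$ whenever $C_{ij}=1$. Write the index of a vector $v$ as $(r-1)p+g$, with $1\leq r\leq K$ and $1\leq g\leq p$. When $v$ arrives, set the weight of $a_gb_j$ to $2K-r$ for every $j$ with $v_j=1$. Each of these changes is an insertion or a weight decrease, and the graph never has more than $2pq=O(n^{1+\beta})$ edges.

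At this point every other edge leaving $a_g$ has weight at least $2K-r+1$. Hence $\dist(a_g,c_i)=2K-r$ if $(Cv)_i=1$, and $\dist(a_g,c_i)\geq 2K-r+1$ otherwise. Since $\eps(2K-r)<1/2$, we conclude that
\[ (Cv)_i=1\iff d(a_g,c_i)<2K-r+1. \]
Over all $N$ vectors we issue $O(Nq)$ updates and read $Np$ estimates.

For (i) we have $q=1$. Let all entries of $C$ and of the vectors be $1$. Then each vector changes all the $p$ estimates $d(a_g,c_i)$, from at least $2K-r+1$ to less than that. This gives $Np=\Omega(n^2/\eps)$ changes.

For (ii), suppose such a data structure exists. Given an OMv instance, choose the least $n$ for which $N$ is at least its dimension, and pad the instance with zeros. This increases the dimension by at most a constant factor. Split the matrix into $O(N^2/(pq))$ blocks of size $p\times q$, padding the last ones with zero columns, and handle each block as above. The full product is obtained by taking disjunctions of the block products. There are polynomially many blocks, so all answers are correct with high probability. Since $n^{2+\beta}/\eps=\Theta(Npq)$ and $q\leq p$, the total time is
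\[ O\left(\frac{N^2}{pq}\cdot\bigl((Npq)^{1-\delta}+Np\bigr)\right)=O\bigl(N^{3-\delta}+N^3/q\bigr). \]
As $q=\Omega(N^{\beta/(1+\gamma)})$, this contradicts the OMv conjecture.
\end{proof}

For $\gamma=0$ the reduction uses only insertions. For $\gamma>0$ it relies on weight decreases, so it does not establish the factor $1/\eps$ for sequences in which each edge is updated only once.

\end{document}
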